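\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{obs}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Slow inverse cascades]
{Slow inverse cascades and the uniqueness threshold in the $L^\infty$ Kato class of the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The condition $\sqrt t\,\|u(t)\|_\infty\to0$, the endpoint of Kato's family of uniqueness classes, is shown not to imply uniqueness for the unforced Navier-Stokes equations on $\R^d$ or $\T^d$, $d\ge2$, for any initial datum. The exact threshold is found: for rates $g$ with a mild monotonicity property, the bound $\|u(t)\|_\infty=O(g(t))$ singles out a solution if and only if $g$ is square integrable. When it is not, every divergence-free distribution is the initial value of infinitely many such solutions, all smooth for $t>0$. In particular, instantaneous blow-up can be slower than Type I. The global solutions on $\R^d$ with small $\sup_t\sqrt t\,\|u(t)\|_\infty$ are then classified: they are parametrized analytically by a neighborhood of zero in $\dot B^{-1}_{\infty,\infty}$, provided each frequency is prescribed at its own diffusion time.
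\end{abstract}
\maketitle

\section{introduction}

A solution of the Navier-Stokes equations (NSE) with rough initial data is usually identified by the rate at which it may grow as $t\downarrow0$. In Kato's theory \cite{K} one requires $t^{(1-d/p)/2}\|u(t)\|_p\to0$, and for $d<p<\infty$ two such mild solutions with the same datum coincide (see \cite{LR} for an account of the theory). At $p=\infty$ the requirement becomes
\begin{equation}\label{kato}
\lim_{t\downarrow0}\sqrt t\,\|u(t)\|_\infty=0 .
\end{equation}
Physically, the Reynolds number based on the diffusion length $\sqrt t$ tends to zero, so one would expect the nonlinearity to be negligible at the start of the motion. The usual argument, however, leads to the divergent integral $\int_0^t(t-s)^{-1/2}s^{-1}ds$. The known uniqueness theorems add a hypothesis, such as the Carleson condition of Koch and Tataru \cite{KT} or continuity in $bmo^{-1}$ \cite{Mi}. As far as we know, it has remained open whether (\ref{kato}) alone is enough.

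\medskip

Non-uniqueness of weak solutions was proved by Buckmaster and Vicol \cite{BV}, and in $L^p_tL^\infty_x$, $p<2$, by Cheskidov and Luo \cite{CL}; see also \cite{Fu} for critical Besov classes. The results closest to ours concern solutions that are smooth after the initial time. Coiculescu and Palasek \cite{CP} found two of them with the same $BMO^{-1}$ datum. Cheskidov, Dai and Palasek \cite{CDP} showed that a solution on $\T^d$ can branch off from a classical one through an inverse cascade starting at infinite frequency, with instantaneous blow-up at the Type I rate $t^{-1/2}$. Cheskidov and Hou \cite{CH} used such cascades to obtain global smooth solutions for data of infinite energy.

In these constructions each level of the cascade is produced by the next one, and a simple count suggests why this does not reach (\ref{kato}). A shear wave
\[
b\lambda\,e^{-\lambda^2t}\sin(\lambda x_2)\,\be_1
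\]
has Reynolds number $b$, and over its lifetime it exerts a mean stress $b^2/4$, whatever the value of $\lambda$. Creating this wave takes a stress of order $b$. Hence the next level needs a Reynolds number of order $\sqrt b$, and the Reynolds numbers cannot stay small.

We let each level be produced by a long band of frequencies $\lambda_j\sim2^j$, with very small Reynolds numbers $b_j$ whose squares add up to the required stress. The accumulation of stress over lacunary frequencies is the mechanism of norm inflation found by Bourgain and Pavlovi\'c \cite{BP} (see also \cite{Y}). To stay under a rate $g(t)$ we need $b_j\lesssim\lambda_j^{-1}g(\lambda_j^{-2})$, so the supply of stress is unlimited exactly when
\begin{equation}\label{div}
\int_0^Tg(t)^2\,dt=\infty .
\end{equation}
The waves within a band are parallel, and the errors they produce are subcritical. For this reason every stage of the construction is an exact smooth solution of the unforced NSE.

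\medskip

Our main result (Theorems \ref{main} and \ref{threshold}) is that (\ref{div}) is the true threshold. If it fails, a datum has at most one solution with $\|u(t)\|_\infty=O(g(t))$; this half follows from \cite{KT}. If it holds, then for \emph{any} classical solution $v$ and \emph{any} divergence-free distribution $u_0$ (with the same mean, on the torus) there is a solution $u$, smooth for $t>0$, such that
\[
u(t)\to u_0\quad\text{as }t\downarrow0,\qquad\|u(t)-v(t)\|_\infty\le g(t)\quad\text{for }0<t\le T .
\]
For example, the bound $\|u(t)\|_\infty=O(t^{-1/2}|\log t|^{-\beta})$ gives uniqueness if and only if $\beta>1/2$. For smooth data the new solutions are weak solutions in the usual sense across $t=0$. They can be taken continuous in $B^{-1}_{\infty,q}$ for a given $q>2$, and with $\int\Theta(\|u(t)\|_\infty)\,dt<\infty$ for a given $\Theta(s)=o(s^2)$. They are not Leray-Hopf solutions, and no example satisfying (\ref{kato}) could be (Remark \ref{energy}).

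\medskip

Since the initial value does not determine a small solution, the last section asks what does. We replace the initial value by another linear functional of $u$, which reads the frequency $\xi$ at times $t\sim|\xi|^{-2}$ and returns the initial value for solutions of the heat equation. With this functional prescribed, the NSE are globally well-posed for small data in the largest critical space $\dot B^{-1}_{\infty,\infty}$, where the Cauchy problem is ill-posed \cite{BP}, and every sufficiently small solution is obtained exactly once (Theorem \ref{class}).

\section{preliminaries}

Let $d\ge2$, and let $X$ be $\R^d$ or $\T^d=(\R/2\pi\mathbb Z)^d$. We write the NSE with unit viscosity as
\begin{equation}\label{nse}
\partial_tu-\Delta u+\cL(u\otimes u)=0,\qquad\dv u=0,\qquad\cL=\PP\dv,
\end{equation}
where $\PP$ is the Leray projection and $(\dv F)_i=\partial_jF_{ij}$. The kernel of $e^{t\Delta}\cL$ is integrable, and
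\begin{equation}\label{oseen}
\|e^{t\Delta}\cL F\|_p\le Ct^{-1/2}\|F\|_p,\qquad1\le p\le\infty .
\end{equation}
A norm without a subscript stands for $\|h\|=\|h\|_2+\|h\|_\infty$. Until Section \ref{sec5}, $T<\infty$ is fixed.

\begin{defin}
A \emph{classical solution} is a solution of (\ref{nse}) lying in $C^\infty([0,T];H^k)$ for all $k$. A \emph{regular solution} is a continuous divergence-free field on $(0,T]\times X$, bounded on $[t_0,T]\times X$ for each $t_0>0$, such that
\begin{equation}\label{mild}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^te^{(t-s)\Delta}\cL(u\otimes u)(s)\,ds,\qquad0<t_0<t\le T .
\end{equation}
It has \emph{trace} $u_0$ if $u(t)\to u_0$ in $\mathcal D'(X)$ as $t\downarrow0$.
\end{defin}

We use two standard facts (see \cite{LR,KNSS}). Regular solutions are smooth for $t>0$. A divergence-free datum in $H^\infty=\bigcap_kH^k$ has a unique local solution in $H^\infty$, which continues as long as it stays bounded.

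If a regular solution with trace $u_0$ belongs to $L^2((0,T)\times X)$, then it is a weak solution of the Cauchy problem with datum $u_0$. To see this, test the equation on $(t_0,T)$ against a divergence-free test field and let $t_0\downarrow0$.

\begin{defin}
A function $g:(0,T]\to(0,\infty)$ is an \emph{admissible rate} if $t^{1/2}g(t)$ is non-decreasing and $t^\gamma g(t)$ is non-increasing for some $\gamma\in(0,1/2)$.
\end{defin}

Such a rate is decreasing and satisfies
\begin{equation}\label{rate}
ct^{-\gamma}\le g(t)\le Ct^{-1/2},\qquad g(s)\le g(t)\max\{(t/s)^\gamma,(t/s)^{1/2}\}.
\end{equation}
For instance, $t^{-1/2}(\log(T_1/t))^{-\beta}$ is admissible if $\beta\ge0$ and $T_1$ is large.

Fix $q\in(2,\infty]$ and norm the space $B=B^{-1}_{\infty,q}$ by
\[
\|h\|_B=\bigl\|\,r^{1/2}\|e^{r\Delta}h\|_\infty\bigr\|_{L^q((0,1),\,dr/r)} .
\]
Convergence in $B$ implies convergence in $\mathcal D'$, and
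\begin{equation}\label{emb}
\|h\|_B\le C_\beta\sup_{0<r<1}r^\beta\|e^{r\Delta}h\|_\infty\le C_\beta\|h\|_\infty,\qquad0\le\beta<1/2 .
\end{equation}

\begin{lem}\label{stab}
Let $v$ be a classical solution and $\gamma\in(0,1/2)$. There are $\eps_0,C>0$ with the following property. Let $U\in C^\infty([0,T];H^\infty)$ be divergence-free and satisfy
\begin{gather*}
\partial_tU-\Delta U+\cL(U\otimes U)=\cL E,\\
\|U(t)-v(t)\|_\infty\le\eps t^{-1/2},\qquad\|E(t)\|\le\eps t^{-1/2-\gamma},
\end{gather*}
with $\eps\le\eps_0$. Then there is a classical solution $u$ with $u(0)=U(0)$, and
\[
\|u(t)-U(t)\|\le C\eps t^{-\gamma},\qquad\|u(t)-U(t)\|_B\le C\eps,\qquad0<t\le T .
\]
\end{lem}

\begin{proof}
While $u$ exists, $z=u-U$ satisfies
\[
z(t)=-\int_0^te^{(t-s)\Delta}\cL F(s)\,ds,\qquad F=E+U\otimes z+z\otimes U+z\otimes z .
\]
Put $V=\sup_t\|v(t)\|_\infty$ and $Z(t)=\sup_{s\le t}s^\gamma e^{-Ls}\|z(s)\|$. We have
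\[
t^\gamma\!\int_0^t\frac{s^{-1/2-\gamma}}{\sqrt{t-s}}\,ds=C,\qquad
t^\gamma\!\int_0^t\frac{e^{-L(t-s)}s^{-\gamma}}{\sqrt{t-s}}\,ds\le CL^{-1/2},
\]
the second bound by splitting at $s=t/2$. Since $s^{-2\gamma}\le Cs^{-1/2-\gamma}$ on $(0,T]$, (\ref{oseen}) gives
\[
Z\le C\eps+C(VL^{-1/2}+\eps)Z+Ce^{LT}Z^2 .
\]
Choose $L$ with $CVL^{-1/2}\le1/4$, and then $\eps_0$ small. As $Z$ is continuous and $Z(0)=0$, we get $Z\le C\eps$. Therefore $u$ stays bounded and exists on $[0,T]$, and the first estimate holds.

It follows that $\|F(s)\|_\infty\le C\eps s^{-1/2-\gamma}$, whence
\[
\|e^{r\Delta}z(t)\|_\infty\le C\eps\int_0^{t+r}\frac{s^{-1/2-\gamma}}{\sqrt{t+r-s}}\,ds\le C\eps r^{-\gamma}.
\]
The second estimate follows from (\ref{emb}).
\end{proof}

\section{Localized Waves; Elementary Stresses}

Let $\Sigma$ be the space of smooth, compactly supported, symmetric matrix fields on $X$; note that $\cL\Sigma\subset H^\infty$. An \emph{elementary stress} is a field $a^2\be\otimes\be$, where $a\in C_c^\infty(X)$ and $\be$ is one of the $d^2$ unit vectors
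\[
\be_i,\qquad\be_{ij}^\pm=(\be_i\pm\be_j)/\sqrt2\quad(i<j).
\]
For each such $\be$ fix $\bk\in\mathbb Z^d\setminus\{0\}$ orthogonal to $\be$, and put $\bn=\bk/|\bk|$. The derivatives along $\be$ and $\bn$ are denoted by $\partial_\be$ and $\partial_\bn$.

Fix an admissible rate $g$ satisfying (\ref{div}), a classical solution $v$ and an elementary stress $a^2\be\otimes\be$. We will add
\[
\psi=\cL(a^2\be\otimes\be)
\]
to $v(0)$, together with a band of waves whose stress removes $\psi$ almost at once. The band starts at a large index $J$, and the constants below do not depend on $J$.

\medskip

Let $\lambda_j=2^j|\bk|$, $\delta=\lambda_J^{-1}\le\min\{1,\sqrt T\}$, and $\omega_j=\lambda_j^{-1}g(\lambda_j^{-2})$ for $j\ge J$. The integral of $g^2$ over $(\lambda_{j+1}^{-2},\lambda_j^{-2})$ is at most $\omega_j^2\log4$, so $\sum_j\omega_j^2=\infty$ by (\ref{div}). Hence we can choose $J'\ge J$ and $0<\sigma\le\delta$ such that
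\begin{equation}\label{norm}
b_j=\sigma\omega_j\qquad\text{satisfy}\qquad\sum_{j=J}^{J'}b_j^2=4 .
\end{equation}
This is the only use of (\ref{div}). With all sums running over $J\le j\le J'$, set
\[
m(t)=\sum b_j\lambda_je^{-\lambda_j^2t},\qquad m_1(t)=\sum b_je^{-\lambda_j^2t},\qquad
\theta(t)=\frac14\sum b_j^2e^{-2\lambda_j^2t}.
\]

By (\ref{rate}), $b_j\le C\delta$ and $b_j\lambda_j\le\delta g(t)\max\{(\lambda_j^2t)^\gamma,(\lambda_j^2t)^{1/2}\}$. Summing over the dyadic frequencies, and using $e^{-y}\le y^{-\gamma}$ for $m_1$, we find
\begin{equation}\label{mb}
m\le C\delta g\ \text{ on }(0,T];\qquad m_1\le m\le C\delta t^{-1/2},\quad m_1\le C\delta t^{-\gamma}\ \text{ on }(0,\infty).
\end{equation}
By (\ref{norm}),
\begin{equation}\label{m2}
\int_0^\infty m^2dt=\sum_{i,j}\frac{b_ib_j\lambda_i\lambda_j}{\lambda_i^2+\lambda_j^2}\le\sum_{i,j}2^{-|i-j|}b_ib_j\le12
\end{equation}
and
\begin{equation}\label{th}
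\theta(0)=1,\qquad0\le\theta(t)\le e^{-t/\delta^2}\le\min\{1,\ \delta t^{-1/2},\ \delta^{2\gamma}t^{-\gamma}\}.
\end{equation}

\medskip

Consider the solutions of the heat equation
\[
\Phi=-\sum b_j\lambda_j^{-1}e^{-\lambda_j^2t}\sin(\lambda_j\bn\cdot x),\qquad
f=\partial_\bn^2\Phi=\sum b_j\lambda_je^{-\lambda_j^2t}\sin(\lambda_j\bn\cdot x).
\]
They are periodic, since $\lambda_j\bn=2^j\bk$, and they satisfy $|\Phi|,|\partial_\bn\Phi|\le m_1$ and $|f|\le m$. The spatial mean of $f^2$ is $-\theta'$. Each of the other frequencies $|\lambda_i\pm\lambda_j|$ in $f^2$ is at least $\lambda_i/2$, so term-by-term integration gives
\begin{equation}\label{G}
f^2=-\theta'(t)+\partial_\bn G,\qquad\partial_\be G=0,\qquad|G|\le2mm_1 .
\end{equation}

Define the localized wave $w$ by
\[
\Psi=\partial_\bn(a\Phi),\qquad w=(\partial_\bn\Psi)\,\be-(\partial_\be\Psi)\,\bn .
\]
It is divergence-free and supported in $\operatorname{supp}a$, and
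\begin{equation}\label{wb}
\|w-af\be\|\le Cm_1,\qquad\|w\|\le Cm .
\end{equation}
Since $(\partial_t-\Delta)\Psi=-\partial_\bn(2\partial_\bn a\,\partial_\bn\Phi+\Phi\Delta a)$, we have
\begin{equation}\label{H}
(\partial_t-\Delta)w=\dv H,\qquad H=(\partial_t-\Delta)\Psi\;(\be\otimes\bn-\bn\otimes\be),\qquad\|H\|\le Cm .
\end{equation}
For the nonlinear term, (\ref{wb}) gives $\|w\otimes w-a^2f^2\be\otimes\be\|\le Cmm_1$, while $\partial_\be G=0$ gives
\[
\dv\bigl(a^2\,\partial_\bn G\;\be\otimes\be\bigr)=\dv\bigl(G\,\partial_\be(a^2)\,\be\otimes\bn-G\,\partial_\bn(a^2)\,\be\otimes\be\bigr).
\]
Together with (\ref{G}) and (\ref{H}), this yields
\begin{equation}\label{weq}
\partial_tw-\Delta w+\cL(w\otimes w)=-\theta'\psi+\cL E_0,\qquad\|E_0\|\le C(m+mm_1).
\end{equation}

\medskip

Now let $U=v+w+\theta\psi$. The terms containing $\theta'$ cancel, and $U$ solves the equation of Lemma \ref{stab} with
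\[
E=E_0-\theta\nabla\psi+U\otimes U-v\otimes v-w\otimes w,\qquad(\nabla\psi)_{ij}=\partial_j\psi_i .
\]
By (\ref{mb}), (\ref{th}), (\ref{wb}) and (\ref{weq}),
\[
\|U-v\|\le C(m+\theta)\le C\delta t^{-1/2},\qquad\|E\|\le C(m+mm_1+\theta)\le C\delta t^{-1/2-\gamma}.
\]
For large $J$ the lemma provides a classical solution
\begin{equation}\label{uJ}
u_J=v+w+\theta\psi+z,\qquad z(0)=0,\quad\|z(t)\|\le C\delta t^{-\gamma},\quad\|z(t)\|_B\le C\delta .
\end{equation}
By (\ref{rate}) and (\ref{mb})--(\ref{th}),
\begin{equation}\label{c1}
\|u_J(t)-v(t)\|\le C\delta^{2\gamma}g(t),\qquad\int_0^T\|u_J(t)\|_\infty^2\,dt\le C .
\end{equation}
Similarly, $\|u_J-v-af\be\|_2\le C\delta^{2\gamma}t^{-\gamma}$, which tends to zero in $L^2(0,T)$. Also $\iint|v||af|\le C\int_0^Tm\le C\delta$, where $\iint$ is taken over $(0,T)\times X$. Hence, by (\ref{m2}),
\begin{equation}\label{c2}
\limsup_{J\to\infty}\iint|u_J|^2\le\iint|v|^2+12\|a\|_2^2 .
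\end{equation}

Next we measure $w$ in $B$. Duhamel's formula for (\ref{H}) on $(t,t+r)$ gives
\[
\|e^{r\Delta}w(t)\|_\infty\le Cm(t+r)+C\delta\le Cm(r)+C\delta .
\]
The function $r^{1/2}m(r)$ is $O(\delta)$ uniformly by (\ref{mb}), and is bounded in $L^2(dr/r)$ by (\ref{m2}). Consequently
\begin{equation}\label{c3}
\sup_{t\ge0}\|w(t)\|_B\le C\delta^{1-2/q}.
\end{equation}

Finally, the initial wave is itself the divergence of a stress. Indeed, $w(0)=\dv S_J=\cL S_J$, where
\[
S_J=\bigl[\Psi\,(\be\otimes\bn+\bn\otimes\be)-2\partial_\be(a\Phi)\,\bn\otimes\bn\bigr]_{t=0}\in\Sigma .
\]
Since $|\Phi|\le\sum b_j\lambda_j^{-1}\le C\delta$, we have $|S_J|\le\sqrt2\,|a|\,|\partial_\bn\Phi(0)|+C\delta$ on $\operatorname{supp}a$, and $S_J=0$ elsewhere. The function $\partial_\bn\Phi(0)$ has period $2\pi2^{-J}$ in each variable and mean square $2$. The Cauchy-Schwarz inequality on each period cell shows that
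\begin{equation}\label{c4}
\limsup_{J\to\infty}\|S_J\|_1\le2\|a\|_1 .
\end{equation}
We record (\ref{uJ})--(\ref{c4}) in the form in which they will be used.

\begin{prop}\label{step}
Let $g$ be an admissible rate satisfying (\ref{div}), $v$ a classical solution and $a^2\be\otimes\be$ an elementary stress. For all large $J$ there are $S_J\in\Sigma$ and a classical solution $u_J$ with
\[
u_J(0)=v(0)+\cL(a^2\be\otimes\be+S_J)
\]
such that, as $J\to\infty$,
\begin{enumerate}
\item[(i)] $\sup_t\|u_J(t)-v(t)\|/g(t)\to0$, and $\int_0^T\|u_J\|_\infty^2\,dt$ stays bounded;
\item[(ii)] $\|S_J\|_1+\|\cL S_J\|_B\le2\|a\|_1+o(1)$;
\item[(iii)] $\sup_t\|u_J(t)-v(t)\|_B\le\|\cL(a^2\be\otimes\be)\|_B+o(1)$;
\item[(iv)] $\iint|u_J|^2\le\iint|v|^2+12\|a\|_2^2+o(1)$.
\end{enumerate}
\end{prop}

The stress delivered has size $\|a\|_2^2$ in $L^1$, while the defect $S_J$ has size $\|a\|_1$, so it pays to concentrate $a$. The next lemma does this with devices from convex integration: decomposition of a stress with squared coefficients \cite{DLS,DS}, and concentration \cite{BV,MS}.

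\begin{lem}\label{split}
Given $R\in\Sigma$ and $\eta>0$, there are $R'\in\Sigma$ and a finite, non-empty list of elementary stresses $R_l$, with amplitudes $a_l$, such that
\begin{enumerate}
\item[(a)] $\sum_l\cL R_l=\cL(R+R')$ and $\|R'\|_1+\|\cL R'\|_B\le\eta$;
\item[(b)] $\sum_l\|a_l\|_2^2\le3d^2\|R\|_1+\eta$ and $\sum_l\|a_l\|_1\le\eta$;
\item[(c)] $\|\cL R_l\|_B\le\eta$ for each $l$, and every partial sum of $\sum_l\cL R_l$ lies within $\eta$, in $B$, of the segment joining $0$ to $\cL R$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(X)$ with $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}R$, and let $\zeta=\chi\,(4|R|^2+\kappa^2)^{1/4}$ with $\kappa>0$. Then
\[
R+d\zeta^2I=\sum_i(\zeta^2+R_{ii})\,\be_i\otimes\be_i+\sum_{i<j}\sum_\pm(\zeta^2\pm R_{ij})\,\be^\pm_{ij}\otimes\be^\pm_{ij},
\]
and $\cL(\zeta^2I)=0$. Each coefficient is the square of a function $\zeta(1\pm R_{ij}/\zeta^2)^{1/2}$ in $C_c^\infty$, and is at most $\frac32\zeta^2\le3|R|+\frac32\kappa\chi^2$. For small $\kappa$, this list satisfies (a) with $R'=0$ and the first part of (b) with $\eta/2$.

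Divide every stress in the list by $N$ and repeat the list $N$ times. The two properties are preserved, and for large $N$ property (c) holds with $\eta/2$.

It remains to concentrate the amplitudes. Let $\rho$ be a smooth $2\pi$-periodic function such that $\rho^2$ has mean $1$ and $|\rho|$ has a small mean $\kappa'$. For each entry $\alpha^2\be\otimes\be$ of the list put
\[
a=\alpha\,\rho(\Lambda\bk\cdot x),\qquad\Lambda\in\mathbb N .
\]
As $\Lambda\to\infty$, $\|a\|_2\to\|\alpha\|_2$ and $\|a\|_1\to\kappa'\|\alpha\|_1$. This gives (b) for small $\kappa'$ and large $\Lambda$.

Let $\Gamma$ be a periodic function with $\Gamma''=\rho^2-1$, and put $\Xi=(\Lambda|\bk|)^{-2}\alpha^2\,\Gamma(\Lambda\bk\cdot x)$. The Airy tensor
\[
A=\partial_\bn^2\Xi\;\be\otimes\be-\partial_\bn\partial_\be\Xi\;(\be\otimes\bn+\bn\otimes\be)+\partial_\be^2\Xi\;\bn\otimes\bn
\]
has zero divergence. So replacing $\alpha$ by $a$ changes $\cL(\alpha^2\be\otimes\be)$ by $\cL Q$, where $Q=(a^2-\alpha^2)\,\be\otimes\be-A$. The leading terms in $Q$ cancel, leaving $|Q|\le C/\Lambda$ and $|\nabla Q|\le C$, with support in $\operatorname{supp}\alpha$. By (\ref{oseen}) and the boundedness of $\PP$ on $L^{2d}$,
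\[
\|e^{r\Delta}\cL Q\|_\infty\le C\min\{\Lambda^{-1}r^{-1/2},r^{-1/4}\}\le C\Lambda^{-1/2}r^{-3/8},\qquad0<r<1 .
\]
Hence $\|Q\|_1+\|\cL Q\|_B\to0$ by (\ref{emb}). If $R'$ is the sum of the tensors $Q$ over the list, then (a) and (c) hold for large $\Lambda$.
\end{proof}

\section{Inverse Cascade}

Fix an admissible rate $g$ satisfying (\ref{div}), a classical solution $v$, a number $\eps>0$, and a continuous function $\Theta\ge0$ on $[0,\infty)$ with $\Theta(s)=o(s^2)$ at infinity. Let $u_0$ be a divergence-free distribution, with the same mean as $v(0)$ if $X=\T^d$.

There are $P_n\in\Sigma$, with $P_0=0$, such that
\begin{equation}\label{targets}
\phi_n=v(0)+\cL P_n\to u_0\qquad\text{in }\mathcal D' .
\end{equation}
Indeed, $u_0-v(0)=\dv A$ for an antisymmetric distribution $A$, by Fourier series on $\T^d$ and by the Poincar\'e lemma on $\R^d$. Approximate $A$ in $\mathcal D'$ by antisymmetric $A_n\in C_c^\infty$, and let $h_n=\dv A_n$. The symmetric field $\Delta^{-1}(\nabla h_n+\nabla h_n^T)$ comes from $A_n$ through a bounded Fourier multiplier, so it lies in $H^\infty$, and its divergence is $h_n$. Take $P_n\in\Sigma$ within $1/n$ of it in $H^1$.

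In two cases we choose $P_n$ differently. If $u_0-v(0)=\cL P$ with $P\in L^1$ symmetric, we take $P_n\to P$ in $L^1$ with
\begin{equation}\label{summ}
\sum_n\|P_{n+1}-P_n\|_1<\infty .
\end{equation}
Then (\ref{targets}) holds because $\cL:L^1\to H^{-d-1}$ is bounded. If moreover $P\in\Sigma$, we take $P_n=P$ for $n\ge1$.

\medskip

We construct classical solutions $v_0=v,v_1,v_2,\dots$ in rounds. Round $n\ge0$ starts from a solution with datum
\begin{equation}\label{ind}
\phi_n+\cL D_n,\qquad D_n\in\Sigma,\qquad\|D_n\|_1+\|\cL D_n\|_B\le2^{-n},
\end{equation}
where $D_0=0$. Apply Lemma \ref{split} to $R=P_{n+1}-P_n-D_n$ with $\eta=\eta_n=2^{-n-4}$. For each entry $a^2\be\otimes\be$ of the list, in order, use Proposition \ref{step} to pass from the current solution $v_i$ to the next one, $v_{i+1}$.

Once $v_i$ is known, choose $0<\tau_i<\min\{\tau_{i-1},2^{-i}\}$, with $\tau_{-1}=T$, such that
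\begin{equation}\label{tau}
\|v_i(t)-v_i(0)\|_B\le2^{-i},\qquad0\le t\le\tau_i .
\end{equation}
Then take $J$ so large that
\begin{align}
\|v_{i+1}(t)-v_i(t)\|&\le2^{-i-1}\min\{\eps,1/g(\tau_i)\}\,g(t),\label{r1}\\
\|v_{i+1}(t)-v_i(t)\|_B&\le2\eta_n,\label{r2}\\
\iint|v_{i+1}|^2&\le\iint|v_i|^2+12\|a\|_2^2+2^{-i},\label{r3}\\
\int_0^T\Theta(\|v_{i+1}\|_\infty)\,dt&\le\int_0^T\Theta(\|v_i\|_\infty)\,dt+2^{-i}.\label{r4}
\end{align}
The first three are possible by (i), (iii) and (iv), together with (c). For the last, (i) shows that $\|u_J(t)\|_\infty$ converges pointwise and is bounded in $L^2(0,T)$. So $\Theta(\|u_J\|_\infty)$ is uniformly integrable, and Vitali's theorem applies.

By (ii) and (b), we may also require that the quantities $\|S_J\|_1+\|\cL S_J\|_B$ arising in the round add up to at most $3\eta_n$. By (a), the round ends with the datum $\phi_{n+1}+\cL D_{n+1}$, where $D_{n+1}$ is the sum of $R'$ and these defects $S_J$. Since $4\eta_n\le2^{-n-1}$, (\ref{ind}) holds for $n+1$. Moreover, (c) and (\ref{ind}) show that for every $v_i$ in round $n$
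\begin{equation}\label{seg}
\operatorname{dist}_B\bigl(v_i(0),[\phi_n,\phi_{n+1}]\bigr)\le2^{-n}+4\eta_n,
\end{equation}
where $[\phi_n,\phi_{n+1}]$ denotes the segment.

\medskip

By (\ref{r1}), $v_i$ converges in $L^2\cap L^\infty$, uniformly on compact subsets of $(0,T]$. The limit $u$ satisfies (\ref{mild}), so it is a regular solution, and
\[
\|u(t)-v_i(t)\|\le2^{-i}\eps\,g(t)\qquad\text{for all }i .
\]
Each $v_i$ is bounded and $g(t)\to\infty$, so $\|u(t)\|_\infty=o(g(t))$ as $t\downarrow0$.

To find the trace, let $\tau_{i+1}\le t\le\tau_i$, and let $n$ be the round in which $v_{i+1}$ is built. For $l\ge i+1$ we have $g(t)\le g(\tau_l)$, so (\ref{r1}) gives $\|u(t)-v_{i+1}(t)\|\le2^{-i-1}$. Combining this with (\ref{emb}), (\ref{r2}), (\ref{tau}) and (\ref{seg}),
\[
\operatorname{dist}_B\bigl(u(t),[\phi_n,\phi_{n+1}]\bigr)\le C(2^{-i}+2^{-n}).
\]
As $t\downarrow0$, both $i$ and $n$ tend to infinity. By (\ref{targets}), $u(t)\to u_0$ in $\mathcal D'$. If $\phi_n=u_0$ for $n\ge1$, the convergence holds in $B$.

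By (\ref{r4}) and Fatou's lemma, $\int_0^T\Theta(\|u\|_\infty)\,dt<\infty$. Likewise, (\ref{r3}) and (b) give
\[
\iint|u|^2\le\iint|v|^2+C\sum_n\bigl(\|P_{n+1}-P_n\|_1+2^{-n}\bigr),
\]
which is finite under (\ref{summ}). This completes the proof of our main result.

\begin{thm}\label{main}
Let $d\ge2$, $X=\R^d$ or $\T^d$, and let $g$ be an admissible rate with $\int_0^Tg^2\,dt=\infty$. Let $\eps>0$, $q\in(2,\infty]$, and let $\Theta\ge0$ be continuous with $\Theta(s)=o(s^2)$ as $s\to\infty$. Let $v$ be a classical solution and $u_0$ a divergence-free distribution, with the same mean as $v(0)$ if $X=\T^d$. Then there is a regular solution $u$ with trace $u_0$ such that
\begin{gather*}
\|u(t)-v(t)\|_2+\|u(t)-v(t)\|_\infty\le\eps\,g(t),\qquad0<t\le T,\\
\lim_{t\downarrow0}\frac{\|u(t)\|_\infty}{g(t)}=0,\qquad\int_0^T\Theta(\|u(t)\|_\infty)\,dt<\infty .
\end{gather*}
In particular, $u$ satisfies (\ref{kato}). If $u_0-v(0)=\PP\dv P$ with $P\in L^1$ symmetric, then $u$ can be chosen in $L^2((0,T)\times X)$, so that it is a weak solution with datum $u_0$. If $P$ is smooth and compactly supported, then $u$ can also be chosen in $C([0,T];B^{-1}_{\infty,q})$.
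\end{thm}

\begin{obs}
On $\T^d$ the condition $P\in L^1$ holds for every $u_0\in H^{-1}$, and so for data in $L^2$ or $BMO^{-1}$. It suffices to take $P=\Delta^{-1}(\nabla h+\nabla h^T)$ with $h=u_0-v(0)$.
\end{obs}

To obtain many solutions with one trace, fix $P_*\in\Sigma$ with $\cL P_*\ne0$. For small $s$ there is a classical solution $v^s$ with datum $v(0)+s\cL P_*$, by Lemma \ref{stab} with $U=v+s\cL P_*$. Given finitely many regular solutions with trace $u_0$, pick a $v^s$ different from all of them. Theorem \ref{main}, applied to $v^s$ with small $\eps$, yields a new one. This works for every divergence-free $u_0$, since we may start from $v=0$ on $\R^d$ and from a constant on $\T^d$.

\medskip

Suppose, on the other hand, that $g$ is admissible and square integrable. Let $u,\tilde u$ be regular solutions with the same trace and with sup norms $O(g)$; periodic fields are viewed as fields on $\R^d$. Put $z=u-\tilde u$, $F=u\otimes z+z\otimes\tilde u\in L^1_tL^\infty_x$, and
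\[
y(t)=z(t)+\int_0^te^{(t-s)\Delta}\cL F(s)\,ds .
\]
Then $y$ solves the heat equation and $\|y(t)\|_\infty\le Ct^{-1/2}$. Its trace is zero, because $\nabla\PP\varphi\in L^1$ for every test field $\varphi$. Extending $y$ by zero to $t<0$ and mollifying in time, we get bounded solutions of the heat equation that vanish initially. Hence $y=0$.

Koch and Tataru \cite{KT} proved that $(u_1,u_2)\mapsto\int_0^te^{(t-s)\Delta}\cL(u_1\otimes u_2)\,ds$ is a bounded bilinear map for the norm
\[
\sup_t\sqrt t\,\|u(t)\|_\infty+\sup_{x,r}\Bigl(r^{-d}\int_0^{r^2}\!\!\int_{|x'-x|<r}|u|^2\,dx'\,dt\Bigr)^{1/2}.
\]
The restrictions of $u$ and $\tilde u$ to $(0,\tau)$ have norm at most $C\|g\|_{L^2(0,\tau)}$, since $g$ is decreasing. So $z=0$ on $(0,\tau)$ for small $\tau$, and then on $(0,T]$ by (\ref{mild}) and (\ref{oseen}). The two arguments together locate the threshold.

\begin{thm}\label{threshold}
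Let $d\ge2$, $X=\R^d$ or $\T^d$, and let $g$ be an admissible rate. Consider the regular solutions with $\|u(t)\|_\infty=O(g(t))$ as $t\downarrow0$. If $\int_0^Tg^2\,dt<\infty$, every distribution is the trace of at most one of them. If $\int_0^Tg^2\,dt=\infty$, every divergence-free distribution is the trace of infinitely many of them, all satisfying (\ref{kato}).
\end{thm}

\begin{obs}
Let $v$ be a classical solution on $[-1,T]$ and take $u_0=v(0)$. Since $u_0-v^s(0)\in\cL\Sigma$, there is a solution $u\ne v$ with all the properties in Theorem \ref{main}, relative to $v^s$. Extended by $v$ for $t\le0$, it is a weak solution on $[-1,T]$, smooth for $t\ne0$ and continuous in $B^{-1}_{\infty,q}$. It is unbounded as $t\downarrow0$, by Theorem \ref{threshold} with the rate $t^{-1/4}$. So the instantaneous blow-up of \cite{CDP} can occur with $\|u(t)\|_\infty=o\bigl((t|\log t|)^{-1/2}\bigr)$. By contrast, at a first singular time $T_*$ Leray's lower bound $c(T_*-t)^{-1/2}$ always holds.
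\end{obs}

\begin{obs}\label{energy}
Suppose two regular solutions with the same trace satisfy (\ref{kato}) and are bounded in $L^2$. Letting $t_0\downarrow0$ in (\ref{mild}) and using (\ref{oseen}) with $p=2$, their difference obeys
\[
\|z(t)\|_2\le o(1)\int_0^t(t-s)^{-1/2}s^{-1/2}\|z(s)\|_2\,ds\qquad\text{as }t\downarrow0,
\]
so they coincide. Thus, for a given trace, all but at most one of our solutions have unbounded energy as $t\downarrow0$. We make no claim about the Leray-Hopf class.
\end{obs}

\section{Classification of the small solutions}\label{sec5}

In this section $X=\R^d$, and regular solutions are defined for all $t>0$. Let $K$ be the Banach space of continuous divergence-free fields on $(0,\infty)\times\R^d$ with
\[
\|u\|_K=\sup_{t>0}\sqrt t\,\|u(t)\|_\infty<\infty .
\]
Let $\dot B$ be the space of divergence-free tempered distributions $h$ with $\|h\|_{\dot B}=\|e^{t\Delta}h\|_K<\infty$. This is the solenoidal part of $\dot B^{-1}_{\infty,\infty}$.

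Fix $\varphi\in C_c^\infty(1,2)$ with $\int\varphi(r)\,dr/r=1$. For $u\in K$ define
\begin{equation}\label{I}
\cI(u)=\int_0^\infty\varphi(-t\Delta)\,e^{-t\Delta}u(t)\,\frac{dt}t .
\end{equation}
The integral is tested against Schwartz fields whose Fourier transforms have compact support away from the origin, so that only a compact range of $t$ contributes. Such tests determine an element of $\dot B$, because $\dot B$ contains no nonzero polynomial. Clearly $\cI(e^{t\Delta}h)=h$.

We solve for each frequency forward in time after its diffusion time, and backward before it, as in the Lyapunov-Perron method. Let $\chi(r)=\int_r^\infty\varphi(r')\,dr'/r'$, so that $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
\begin{gather*}
\cB(u_1,u_2)(t)=\int_0^\infty M_{t,s}\,(u_1\otimes u_2)(s)\,ds,\\
M_{t,s}=\bigl(\chi(-s\Delta)-\mathbf 1_{s<t}\bigr)\,e^{(t-s)\Delta}\cL .
\end{gather*}

For $s>t$, write $M_{t,s}=[\chi(-s\Delta)e^{-2s\Delta}]\,e^{(t+s)\Delta}\cL$. The symbol of the bracket is a dilate of a fixed function in $C_c^\infty$. For $t/2\le s<t$, use the boundedness of $\chi(-s\Delta)$ on $L^\infty$. For $s<t/2$, write $\chi(-s\Delta)-1=s\Delta\,\chi_1(-s\Delta)$ with $\chi_1(r)=(1-\chi(r))/r$. Here $\chi_1(|\xi|^2)$ is a smooth symbol of order $-2$, so its kernel is integrable. With (\ref{oseen}), these observations give
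\[
\|M_{t,s}\|_{L^\infty\to L^\infty}\le C
\begin{cases}
s\,t^{-3/2},&0<s<t/2,\\
(t-s)^{-1/2},&t/2\le s<t,\\
s^{-1/2},&s>t.
\end{cases}
\]
The integral of the right-hand side against $ds/s$ is $Ct^{-1/2}$, with no logarithmic divergence. Therefore
\begin{equation}\label{bil}
\|\cB(u_1,u_2)\|_K\le C_*\|u_1\|_K\|u_2\|_K .
\end{equation}

For $0<t_0<t$, the definition of $M_{t,s}$ shows that $\cB=\cB(u_1,u_2)$ satisfies
\begin{equation}\label{Bmild}
\cB(t)=e^{(t-t_0)\Delta}\cB(t_0)-\int_{t_0}^te^{(t-s)\Delta}\cL(u_1\otimes u_2)(s)\,ds .
\end{equation}
In particular $\cB$ is continuous, so it lies in $K$. Also $\cI(\cB)=0$ by Fubini's theorem, since for $\xi\ne0$ and $s>0$
\[
\int_0^\infty\varphi(t|\xi|^2)\bigl(\chi(s|\xi|^2)-\mathbf 1_{s<t}\bigr)\frac{dt}t=0 .
\]

By (\ref{Bmild}), $u\in K$ is a regular solution if and only if $y=u-\cB(u,u)$ solves the heat equation. In that case $y(t)=y(1)-\Delta\int_t^1y\,ds$ has a tempered limit $h$ as $t\downarrow0$, and $y=e^{t\Delta}h$. Hence $h\in\dot B$ and $h=\cI(y)=\cI(u)$. So the regular solutions in $K$ with $\cI(u)=h$ are exactly the solutions in $K$ of
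\begin{equation}\label{fix}
u=e^{t\Delta}h+\cB(u,u).
\end{equation}

Let $\eps_*=1/(8C_*)$. If $\|h\|_{\dot B}<\eps_*$, then by (\ref{bil}) the right-hand side of (\ref{fix}) maps the ball $\|u\|_K\le2\eps_*$ into itself, with Lipschitz constant at most $1/2$. The fixed point is analytic in $h$ by the implicit function theorem. Conversely, if $u$ is a regular solution with $\|u\|_K\le\eps_*/2$, then (\ref{fix}) gives $\|\cI(u)\|_{\dot B}<\eps_*$. The outcome is a complete description of the small solutions.

\begin{thm}\label{class}
Let $d\ge2$. There is $\eps_*>0$ such that for each $h\in\dot B$ with $\|h\|_{\dot B}<\eps_*$ there is exactly one regular solution $u_h$ on $(0,\infty)\times\R^d$ with $\|u_h\|_K\le2\eps_*$ and $\cI(u_h)=h$. The map $h\mapsto u_h$ is real analytic, and
\[
\tfrac23\|h-h'\|_{\dot B}\le\|u_h-u_{h'}\|_K\le2\|h-h'\|_{\dot B}.
\]
Every regular solution with $\|u\|_K\le\eps_*/2$ is of this form.
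\end{thm}

\begin{obs}
The functional (\ref{I}) commutes with translations, rotations and the scaling of the NSE. By uniqueness, so does the map $h\mapsto u_h$. In particular, periodic $h$ give periodic solutions.
\end{obs}

\begin{obs}
Take $v=0$ and $\eps$ small in Theorem \ref{main} on $\R^d$. Then $u(T/2)$ is small in $L^d$, so by \cite{K} the solution is global and $\|u\|_K$ is as small as we please. Thus the traces of the solutions $u_h$, with $h$ in an arbitrarily small ball of $\dot B$, include every divergence-free distribution. The solutions that the initial value fails to distinguish are all separated by $\cI$.
\end{obs}

\end{document}
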